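# Counterexamples to the fractional De Giorgi conjecture in dimension nine, for every order

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $s\in(0,1)$ we construct a monotone solution of $(-\Delta)^sU=U-U^3$ in $\mathbb R^9$ which has limits $\pm1$ and is not one-dimensional. We also construct a global minimizer in $\mathbb R^8$ which is not one-dimensional.

## 1. Introduction

Let $s\in(0,1)$ and $L=(-\Delta)^s$. Let $f\in C^\infty([-1,1])$ be odd, with $f(1)=0$ and $f''<0$ on $(0,1)$. Examples are $U-U^3$ and $\sin\pi U$. A *solution* means a solution of
$$LU=f(U),\qquad |U|\le1\quad\text{in }\mathbb R^n.$$
The fractional De Giorgi problem asks in which dimensions every solution with $\partial_nU>0$ is one-dimensional. The companion problem asks the same for global minimizers of the energy.

**Previous results.** Monotone solutions are one-dimensional in the following cases (see the introduction of [FS] for references):

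- $n=2$, by Cabré–Solà-Morales, Cabré–Sire and Sire–Valdinoci;
- $n=3$, by Cabré–Cinti and Dipierro–Farina–Valdinoci;
- $n=4$ and $s=1/2$, by Figalli–Serra.

For $s\ge1/2$, Savin [S] proved that global minimizers are one-dimensional if $n\le7$, and that monotone solutions with limits $\pm1$ are one-dimensional if $n\le8$. Dipierro, Serra and Valdinoci [DSV] proved the same for $s<1/2$ close to $1/2$.

For the Laplacian, del Pino, Kowalczyk and Wei [dPKW] found monotone counterexamples in $\mathbb R^9$. Liu, Wang and Wei [LWW] found non-planar minimizers in $\mathbb R^8$; see also [LS].

For $s\in(1/2,1)$, a monotone counterexample by gluing was announced in [CLW]; I have not found a published proof. For $s\le1/2$, I know of no counterexample to either problem in any dimension. The sharp-interface problem was settled very recently: the Simons cone minimizes the fractional perimeter, by Novaga–Paolini [NP] for orders near one and by del Pino–Wei [dPW] for all orders.

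**New results.** Write points of $\mathbb R^9$ as $X=(x,y,t)\in\mathbb R^4\times\mathbb R^4\times\mathbb R$. Let $g$ be the increasing solution on $\mathbb R$ with $g(0)=0$ and $g(\pm\infty)=\pm1$.

**Theorem 1.** For every $s\in(0,1)$ there is a solution $U$ in $\mathbb R^9$ which is not one-dimensional and satisfies
$$\partial_tU>0,\qquad \lim_{t\to\pm\infty}U(x,y,t)=\pm1\quad\text{for all }x,y.$$

**Theorem 2.** For every $s\in(0,1)$ there is a global minimizer $V$ in $\mathbb R^8$ such that $V-g\big((|x|-|y|)/\sqrt2\big)\to0$ at infinity. In particular, $V$ is not one-dimensional.

Adding variables gives examples in all higher dimensions. Thus both dimension bounds in [S] and in [DSV] are sharp. For $s<1/2$ the proof uses two geometric facts from the preprint [dPW], stated in Section 2(D). For small $s$ I do not claim that the dimensions are optimal; the cone in [P] suggests that they are not.

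**Method.** The construction loosely resembles the scheme used by Dipierro, Novaga, Valdinoci and Villa [DNVV] for nonlocal planelike minimizers, which goes back to [CT]. One solves a single auxiliary problem that encodes an ordered family of interfaces, bounds the position of this family uniformly, and uses the ordering as a calibration.

Here the Simons cone replaces the plane, and a double obstacle problem with forcing $\varepsilon t$ replaces the cell problem. The uniform bound comes from barriers made by deforming the exact saddle solution, so no gluing is needed. Barriers along leaves on either side of the cone come from [BDG, LWW]. The idea of tuning a parameter to keep the limit nontrivial comes from [JM].

## 2. Notation and quoted results

Put
$$a=|x|,\quad b=|y|,\quad r=\sqrt{a^2+b^2},\quad \rho=\frac{a+b}{\sqrt2},\quad z=\frac{a-b}{\sqrt2}.$$
Then $z$ is the signed distance to $\mathcal C=\{a=b\}$. Functions on $\mathbb R^8$ are also regarded as $t$-independent functions on $\mathbb R^9$. Solutions and barriers below depend only on $(a,b,t)$, unless they are translated. From now on, *monotone* means nondecreasing in $a$ and nonincreasing in $b$, and *odd* means odd in $z$.

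**(A) Standard facts.** Solutions are smooth with bounded derivatives. If $w\ge0$ is bounded in $\mathbb R^n$ and $|Lw|\le Cw+k$ in $B_{2K}$, Harnack's inequality gives $\sup_{B_K}w\le C'(\inf_{B_K}w+k)$.

Fix $A>\|f'\|_\infty$ and put $F(w)=w+f(w)/A$ and $\mathcal G=A(L+A)^{-1}$. Then $F$ is an increasing self-map of $[-1,1]$, and the equation reads $U=\mathcal GF(U)$. The kernel of $\mathcal G$ is an average of heat kernels and is $O(|X|^{-n-2s})$ at infinity. The operator $\mathcal G$ maps $L^\infty$ boundedly into a Hölder space and preserves monotonicity. It improves positivity, and on odd functions it improves positivity in $\{z>0\}$.

**(B) The saddle solution** [Ci, FS]. There is a unique odd solution $u(a,b)$ in $\mathbb R^8$ which is positive in $\{z>0\}$. It is monotone, and $u-g(z)\to0$ at infinity together with its gradient.

Fix $\sigma\in(0,1/4)$ and $c_0>0$ with $f'(w)\le-c_0$ for $|w|\ge1-2\sigma$. Fix $K_0\ge2$ with $|u|\ge1-\sigma$ for $|z|\ge K_0$.

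**(C) Calibration** [CEF]. A solution with $\partial_tU>0$ and limits $\pm1$ as $t\to\pm\infty$ is a global minimizer. It is calibrated by its ordered translates.

**(D) Geometry.** Let $\kappa=\min(2,1+2s)$. For a hypersurface with signed distance $d$, define its curvature by $H=-\Delta d$ if $s\ge1/2$, and by $H=L(\operatorname{sgn}d)$ if $s<1/2$. The linearization of $H$ on the graphs $\{z=-h(\rho,t)\}$ is
$$Jh=-\Big(h_{\rho\rho}+h_{tt}+\frac6\rho h_\rho+\frac6{\rho^2}h\Big)\qquad(s\ge1/2),$$
$$Jh(X)=2c_s\,\mathrm{PV}\!\int_{\mathcal C}\frac{h(X)\,\nu(X)\cdot\nu(Y)-h(Y)}{|X-Y|^{9+2s}}\,dY\qquad(s<1/2).$$
Here $\nu=\nabla z$ and $c_s$ is the constant in the kernel of $L$; see [DdPW]. By homogeneity, $J\rho^{-\gamma}=\Lambda(\gamma)\rho^{-\gamma-\kappa}$.

There are exponents $1<\gamma_1<\gamma_0<\gamma_2<5$ such that
$$\Lambda<0\text{ on }[0,\gamma_1),\qquad\Lambda(\gamma_1)=0,\qquad\Lambda>0\text{ on }(\gamma_1,\gamma_2],\tag{1}$$
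$$H\ge c\,r^{-\gamma_0-\kappa}\quad\text{on }\Gamma_1=\{b^2-a^2=r^{1-\gamma_0}\}.\tag{2}$$
The signed distance $d_1$ to $\Gamma_1$ is taken positive on the side containing $\mathcal C$.

For $s<1/2$, take $\gamma_0=3$. Then (2) is [dPW, Lemma 3.1] with perimeter order $2s$. By [dPW, Section 4], $\Lambda$ changes sign exactly at some $\gamma_1\in(1,2)$ and at $6-2s-\gamma_1>3$, which gives (1).

For $s\ge1/2$ we have $\Lambda(\gamma)=(\gamma-2)(3-\gamma)$, and we take $\gamma_0=5/2$. With $q=(a^2-b^2)/r^2$, the level sets of $r^{7/2}q$ have
$$H=-\frac qr\cdot\frac{\frac{833}8q^2+(1-q^2)}{\big(\frac{49}4q^2+4(1-q^2)\big)^{3/2}}.$$
On $\Gamma_1$ we have $q=-r^{-7/2}$, and (2) follows.

## 3. Estimates for the saddle solution

Let $W(X,\lambda)$ and $W_\infty(X,\lambda)$ be the Caffarelli–Silvestre extensions [CS] of $u$ and $\operatorname{sgn}z$. They are convolutions with the Poisson kernel $c\lambda^{2s}(|X|^2+\lambda^2)^{-(n+2s)/2}$. The symbols $\nabla$ and $\Delta$ act only on $X$. Since $u$ is monotone, $W_z\ge0$.

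**Lemma 1.**

(i) We have $|\nabla^kW|\le C_k(1+|z|+\lambda)^{-k}$. Also $\lambda^k|\nabla^k(W-W_\infty)|\to0$ uniformly as $\lambda\to\infty$.

(ii) On $\{|z|\le\rho/2\}$, the quantity $(1+\lambda)(|W_\rho|+\rho|\nabla W_\rho|)$ is bounded. It tends to $0$ as $(1+|z|+\lambda)/\rho\to0$.

(iii) We have $W_z\ge c/\lambda$ if $\lambda\ge1$, $|z|\le6\lambda$ and $\lambda/\rho$ is small.

*Proof.* (i) Let $S=|z(X)|/2\ge K_0$, so that $f'(u)\le-c_0$ in $B_S(X)$. We prove $|\nabla^ku(X)|\le CS^{-k}$ by induction on $k$.

Take concentric balls $B'\subset B''\subset B_S(X)$ whose radii, and the difference of whose radii, are comparable to $S$. Let $\chi$ be a cutoff in $B''$ equal to $1$ on an intermediate ball. Put $M=\sup_{B''}|\nabla^ku|$. Then $\phi=\nabla^k(\chi u)$ satisfies $|\phi|\le M+CS^{-k}$ everywhere, and $L\phi-f'(u)\phi=O(S^{-k})$ within distance $cS$ of $B'$.

Compare $\phi$ with $(M+CS^{-k})(1-\chi_1+CS^{-2s})+CS^{-k}$, where $\chi_1$ is a cutoff in that neighborhood of $B'$. This gives
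$$\sup_{B'}|\nabla^ku|\le C(S^{-2s}M+S^{-k}).$$
Finitely many iterations prove the claim.

The bound on $W$ follows by differentiating the kernel if $\lambda\ge1+|z|$, and by splitting $u=\chi u+(1-\chi)u$ otherwise. The last assertion holds because $\{|z|\le K\}$ has density at most $CK/\lambda$ in every ball of radius $\lambda$.

(ii) *A Liouville property.* Suppose for this paragraph that $z$ is a linear coordinate. We claim that a bounded odd solution of $Lw=f'(g(z))w$ vanishes.

Put $\psi=g+\operatorname{sgn}(z)g'$. On $\{z>0\}$ we have $\inf\psi>0$ and
$$L\psi-f'(g)\psi\ge f(g)-gf'(g).$$
By concavity, the right side has a positive lower bound on each set $\{z\ge z_0>0\}$.

Suppose $M=\sup_{z>0}w/\psi>0$. Since $w$ is odd and Lipschitz, a maximizing sequence $X_j$ stays in some $\{z\ge z_0\}$. The odd function $\phi=M\psi-w$ is nonnegative in $\{z>0\}$, and $\phi(X_j)\to0$. Pairing each point with its reflection gives $\limsup L\phi(X_j)\le0$. This contradicts $L\phi-f'(g)\phi\ge cM$. Applying the same argument to $-w$ proves the claim.

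*The dilation field.* In $\mathbb R^8$ put $w_\epsilon(X)=\big(u((1+\epsilon)X)-u(X)\big)/\epsilon$. Then $Lw_\epsilon=c_\epsilon w_\epsilon+O(1)$, where $c_\epsilon\to f'(u)$ uniformly by (B).

Suppose $\sup|w_\epsilon|$ is unbounded as $\epsilon\to0$. Normalize and recenter at almost maximum points, which must tend to infinity. The limit is a nonzero bounded function. It either solves $Lw=f'(1)w$, or is odd and solves $Lw=f'(g(z))w$. Both are impossible.

Hence $w=\rho u_\rho+zu_z$ is bounded. It solves $Lw=f'(u)w+2sf(u)$, so its derivatives are bounded too. In one dimension, $zg'$ solves the corresponding equation, and it is bounded by (i). The same compactness argument therefore gives $w-zg'(z)\to0$ at infinity, and $w\to0$ as $|z|\to\infty$.

*Conclusion.* Let $\widehat w$ be the extension of $w$. By scaling,
$$\rho W_\rho=\widehat w-zW_z-\lambda W_\lambda.$$
Each term on the right is bounded and has gradient $O(1/(1+\lambda))$. This proves the boundedness in (ii), and also $|W_\rho|\le C/\rho$.

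Now let $(1+|z|+\lambda)/\rho\to0$ along a sequence, and rescale by $1+\lambda$ about these points. If $|z|/(1+\lambda)$ stays bounded, then $z$ becomes a linear coordinate. The pair $(u,w)$ converges to a rescaling of $(g,zg')$, or to $(\operatorname{sgn}z,0)$. For both pairs the right side above vanishes identically.

If instead $|z|/(1+\lambda)\to\infty$, then $(u,w)\to(\pm1,0)$ and $\nabla(zW_z)=O(1/|z|)$. In either case $(1+\lambda)\nabla(\rho W_\rho)\to0$, which proves (ii).

(iii) This follows from the same compactness, because the extensions of $g$ and of $\operatorname{sgn}$ have positive $z$-derivative. ∎

## 4. Barriers

Each barrier has the form
$$v=u(\tilde a,b),\qquad d=\frac{\tilde a-b}{\sqrt2},\qquad\Gamma=\{d=0\}.$$
It comes with a length scale $\ell(X)$ and an amplitude $m(X)$. Near $\Gamma$, the function $d$ will be the signed distance to $\Gamma$. We always assume that $\inf\ell$ is large. All estimates are uniform once the constants $c,C,C_k$ in the following definitions are fixed.

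**Leaves.** In a thin tube $\{|d_1|\le c(1+r)\}$ put $\zeta_1=(b+\sqrt2d_1)^2-a^2$. This is positive because $d_1>z$. Using a partition of unity, glue it to a smooth function which equals $r^{1-\gamma_0}$ for $r\ge1$ and is at least $1$ for $r\le1$. Then $\zeta_1>0$, the function $a^2+\zeta_1-b^2$ has the sign of $d_1$, and $|\nabla^k\zeta_1|\le C_k(1+r)^{1-\gamma_0-k}$.

For large $R$ set
$$\zeta=R^2\zeta_1(\cdot/R),\quad\tilde a=\sqrt{a^2+\zeta},\quad\ell=\sqrt{R^2+r^2},\quad m=R^{1+\gamma_0}\ell^{-\gamma_0}.$$
Denote the resulting functions by $v_R$ and $d_R$. Then $v_R\ge u$, and $|d_R|\ge c\ell$ outside the dilated tube. By (2), $H\ge c\,m\ell^{-\kappa}$ on $\Gamma=R\Gamma_1$.

**Graphs.** Let $h(\rho,t)$ vanish for $\rho\le c\inf\ell$ and satisfy $|\nabla^kh|\le C_k\min(m,1)\ell^{-k}$ for all $k\ge0$. We allow two kinds of weights.

- **(G1)** $\ell=\sqrt{R^2+r^2}$, and $m>0$ is bounded, with $|\nabla^km|\le C_km\ell^{-k}$ and
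$$m(X')\le Cm(X)\big(1+|X-X'|/\ell(X')\big)^5.\tag{3}$$
- **(G2)** $\ell$ and $m$ are constants.

The weights of a leaf also satisfy (G1).

Let $d_\Gamma$ be the signed distance to $\Gamma=\{z=-h\}$. Put
$$d=z+\chi(z/\ell)(d_\Gamma-z),\qquad\tilde a=a+\sqrt2(d-z),$$
where $\chi$ is a cutoff to a small neighborhood of $0$. Then $|\nabla^k(d-z)|\le C_km\ell^{-k}$. On a strip $\{|z|\le K\}$ we have
$$d-z=h+O\big(\min(m,1)^2\ell^{-2}\big),\qquad v-u\asymp d-z.\tag{4}$$
The second relation follows from (B), and its constants depend only on $K$ and $\sup|h|$.

At points of $\Gamma$ with $r\ge c\ell$,
$$H=Jh+o(m\ell^{-\kappa})\qquad\text{as }\ell\to\infty.\tag{5}$$
For $s\ge1/2$ this is Taylor's formula. For $s<1/2$, move $\mathcal C$ with velocity $\xi=-h\nabla z$ through the surfaces $\Gamma^\tau=\{z=-\tau h\}$. At a moving point $X_\tau$, the first variation formula gives
$$\frac{dH}{d\tau}=2c_s\,\mathrm{PV}\!\int_{\Gamma^\tau}\frac{(\xi(Y)-\xi(X_\tau))\cdot\nu_\tau(Y)}{|X_\tau-Y|^{9+2s}}\,dY,$$
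which equals $Jh$ at $\tau=0$. Rescale by $\ell$ and divide $\xi$ by $m$. On compact sets away from $\{r=0\}$, the surfaces $\Gamma^\tau$ and $\mathcal C$ become smoothly close, and $\xi$ stays bounded in every $C^k$. By (3), or by boundedness in case (G2), neighborhoods of $\{r=0\}$ and of infinity contribute uniformly little. This proves (5).

For both kinds of barrier, define
$$\mathcal R=Lv-f(v),\qquad\mu=m\,\ell^{-2}\int_1^\ell S^{-2s}\,dS.$$
Thus $\mu/m$ is comparable to $\ell^{-1-2s}$, $\ell^{-2}\log\ell$ or $\ell^{-2}$, according as $s<1/2$, $s=1/2$ or $s>1/2$.

**Lemma 2.** (a) $|\mathcal R|\le C\mu$ everywhere.

(b) Given $c_1>0$ and $K\ge2$, there is $c_2>0$ with the following property. For each $\epsilon>0$ there is $\theta>0$ such that, if $X_0\in\Gamma$, $\ell(X_0)$ is large, and
$$r\ge c_1\ell,\qquad\pm H\ge c_1m\ell^{-\kappa}\qquad\text{at }X_0,\tag{6$\pm$}$$
then $\pm\mathcal R\ge-\epsilon\mu$ in $B_{\theta\ell(X_0)}(X_0)$, and $\pm\mathcal R\ge c_2\mu$ in $B_K(X_0)$.

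*Proof.* Put $Z=W(\tilde a,b,\lambda)$ and $E=\Delta Z-(\Delta W)(\tilde a,b,\lambda)$. Then
$$\Delta Z+Z_{\lambda\lambda}+\frac{1-2s}\lambda Z_\lambda=E.$$
The trace of $Z$ is $v$, and its normalized Neumann datum is $(Lu)(\tilde a,b)=f(v)$. Apply Green's identity to $Z$ and the extension of a test function. The boundary terms at infinity vanish, and we get
$$\mathcal R(X)=-c\int_0^\infty\!\!\int_{\mathbb R^9}\frac{\lambda\,E(X',\lambda)}{(|X-X'|^2+\lambda^2)^{(9+2s)/2}}\,dX'\,d\lambda.\tag{7}$$

*The size of $E$.* Let $\tilde\rho=\sqrt2b+d=\rho+(d-z)$. We have $\Delta\rho=6\rho/(\rho^2-z^2)$ and $\Delta z=-6z/(\rho^2-z^2)$. Hence, in the tube of a leaf or on the support of $d-z$ for a graph,
$$\begin{aligned}E={}&(|\nabla\tilde\rho|^2-1)W_{\rho\rho}+2\nabla\tilde\rho\cdot\nabla d\;W_{\rho z}+(|\nabla d|^2-1)W_{zz}\\&+\Big(\Delta\tilde\rho-\frac{6\tilde\rho}{\tilde\rho^2-d^2}\Big)W_\rho+QW_z,\qquad Q=\Delta d+\frac{6d}{\tilde\rho^2-d^2}.\end{aligned}\tag{8}$$
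Here $W$ is evaluated at $(\tilde\rho,d,\lambda)$, and $\tilde\rho\ge c\ell$.

All five coefficients vanish when $d\equiv z$. So the first three are $O(m/\ell)$, the last two are $O(m\ell^{-2})$, and $\nabla Q=O(m\ell^{-3})$. For a leaf in the region $r\le CR$, these bounds follow by scaling, since $b$ and $d$ are smooth in the tube. The third coefficient vanishes unless $|d|\ge c\ell$. On $\Gamma$ we have $Q=\Delta d$.

Outside the tube of a leaf, with primes denoting derivatives in $a^2$,
$$E=(4x\cdot\nabla_x\zeta+|\nabla\zeta|^2-4\zeta)W''+(\Delta\zeta)W'+2\nabla_y\zeta\cdot\nabla_yW'.$$
There $|d|\ge c\ell$. So Lemma 1(i) and evenness in $a$ give $\ell|W'|+\ell^2|\nabla_yW'|+\ell^3|W''|\le C/(1+\lambda)$.

By Lemma 1 we conclude in all cases that
$$|E|\le\frac{C\,e_0}{1+\lambda},\qquad\frac1{|B_S|}\int_{B_S(X)}e_0\le\frac{Cm(X)}{\ell(X)(\ell(X)+S)}.$$
Here $e_0=m\ell^{-2}$ for (G1) weights, and the average bound follows from (3) and the local integrability of $r^{-7}$. For (G2) weights, $e_0=m\ell^{-2}\mathbf 1_{\{|z|\le\ell\}}$.

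Thus the dyadic shell $S\le|(X'-X,\lambda)|\le2S$ contributes to (7) at most
$$C\,S^{1-2s}\min(S,1)\,\frac{m}{\ell(\ell+S)}.\tag{9}$$
Summing proves (a). We prove (b) for the plus sign; the other case is the same.

*The case $s\ge1/2$.* For fixed $\theta$, the shells with $S\ge\theta\ell$ contribute $O(m\ell^{-1-2s})=o(\mu)$. Take $\theta$ small and $\ell$ large. Within distance $3\theta\ell$ of $(X_0,0)$, formula (8) and Lemma 1(ii) give
$$-E\ge m\ell^{-2}\Big(\frac{c_1}2W_z-\frac{\epsilon'}{1+\lambda}\Big),$$
with $\epsilon'$ as small as we wish. The second term contributes at most $C\epsilon'\mu$, and the first is nonnegative.

If $X\in B_K(X_0)$, apply Lemma 1(iii) on the part $\lambda\ge S/2$ of each shell with $K\le S\le\theta\ell$. The first term then contributes at least $c\,m\ell^{-2}\int_K^{\theta\ell}S^{-2s}dS$. For large $\ell$ this is at least $2c_2\mu$, with $c_2$ independent of $\theta$.

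*The case $s<1/2$.* Let $E_\infty$ be formed from $W_\infty$ as $E$ is from $W$. We claim that $H(X_0)$ equals the right side of (7) at $X_0$, with $E_\infty$ in place of $E$.

To see this, apply Green's identity to $u_j=u(j\,\cdot)$, keeping $\tilde a$ fixed. The Neumann datum vanishes at $X_0$. The corresponding errors are bounded by $Ce_0/\lambda$, which is integrable in (7) because $s<1/2$. So the right sides converge.

On the left, let $v_j=u_j(\tilde a,b)$. Oddness and the bounds $|\partial_\rho u_j|\le C/\rho$ and $|\partial_zu_j|\le C/|z|$ give, for small $Y$ and uniformly in $j$,
$$|v_j(X_0+Y)+v_j(X_0-Y)|\le C|Y|+C\min\Big(1,\frac{|Y|^2}{|Y\cdot\nabla d(X_0)|}\Big).$$
This is integrable against $|Y|^{-9-2s}$ near $0$. Hence $Lv_j(X_0)\to H(X_0)$, which proves the claim.

Now compare this integral with (7) at $X\in B_{\theta\ell}(X_0)$. By (9) and its analogue for $E_\infty$, the shells with $S/\ell$ very small or very large contribute an arbitrarily small multiple of $\mu$. So does the part of the remaining shells where $\lambda/\ell$ is very small. On what is left, the two kernels are close when $\theta$ is small, and $E-E_\infty=o(e_0/\lambda)$ by Lemma 1(i).

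Hence $|\mathcal R(X)-H(X_0)|\le\epsilon'\mu$, with $\epsilon'$ as small as we wish. Since $\mu\asymp m\ell^{-\kappa}$, this proves (b). ∎

The next lemma reduces comparison with $v$ to a neighborhood of $\Gamma$.

**Lemma 3.** Given $c_1$ and $K$, there are $\delta,C>0$ such that the following holds for every large $\ell_0$. Let $\Sigma\supset\{|d|\le K_0\}$. Let $V:\mathbb R^9\to[-1,1]$ be locally $C^{2s+\alpha}$ for some $\alpha>0$, with $LV\le f(V)$ on $\{V>v\}$. Suppose that
$$V\le v+\delta\mu\ \text{ on }\Sigma\cup\{\ell\le\ell_0\},\qquad V\le-1+2\sigma\ \text{ on }\{d<0,\ \ell>\ell_0\}\setminus\Sigma.$$
Then:

(a) $V\le v+C\mu$ everywhere.

(b) $V(X)<v(X)+\delta\mu(X)$ if $\ell(X)\ge\ell_0$ and $X\in B_K(X_0)$ for some $X_0\in\Gamma$ satisfying (6+).

The symmetric statement holds for lower bounds on supersolutions. It uses (6−) and assumes $V\ge1-2\sigma$ on $\{d>0,\ \ell>\ell_0\}\setminus\Sigma$.

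*Proof.* Choose $\delta$ with $\delta\|f'\|_\infty\le c_2/2$, and apply Lemma 2 with $\epsilon=c_0\delta/2$. Put $e=(\delta+C_1\beta)\mu$ with $C_1$ large. For (a), take $\beta\equiv1$. For (b), take a cutoff with $\beta=0$ in $B_{\theta\ell/2}(X_0)$ and $\beta=1$ outside $B_{\theta\ell}(X_0)$.

The weight $\mu$ satisfies (3) with exponent $7$, or is constant. So its averages over balls centered at $X$ are at most $C\mu(X)$. Hence $|Le|\le C_\theta\ell^{-2s}\mu$. By Lemma 2,
$$\mathcal R+Le+c_0e\ge0\quad\text{on }\{\ell\ge\ell_0\}.$$

Put $w=V-v-e$. A point where $w>0$ lies outside $\Sigma$ and has $\ell>\ell_0$. At such a point, $V$ and $v$ both lie in $[1-2\sigma,1]$ or both lie in $[-1,-1+2\sigma]$. Therefore
$$Lw\le-c_0(V-v)-\mathcal R-Le\le-c_0w.$$
Evaluate this at a maximum of $w-\eta(1+|X|^2)^{s/2}$ and let $\eta\to0$. We get $w\le0$, which proves (a).

If equality held in (b), then $X$ would be a maximum point of $w$. This would give
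$$0\le Lw(X)\le\big(\delta\|f'\|_\infty-c_2+o(1)\big)\mu(X)<0.\qquad∎$$

**Lemma 4 (confinement).** There is a point $P\in\mathbb R^8$ with the following property. Let $V:\mathbb R^8\to[-1,1]$ be monotone and locally $C^{2s+\alpha}$, with $LV\le f(V)$ on $\{V>u\}$. If $V\le u+C_V(1+r)^{-\gamma_2}$ for some constant $C_V$, then $V(P)<-1/2$.

*Proof.* Use the leaves with $R\ge R_0$, where $R_0$ is large and independent of $V$. Put $\Sigma_R=\{|d_R|\le K_0\}$, which lies in $\{r\ge R/2\}$.

On $\Sigma_R$ we have $d_R-z\ge cm$, so $v_R-u\ge c\min(m,1)$ by (B). Since $\gamma_2>\gamma_0$, it follows that $V<v_R$ on $\Sigma_R\cap\{r\ge r_*\}$, with $r_*$ independent of $R$. In particular, for large $R$,
$$V<v_R+\delta\mu\quad\text{on }\Sigma_R.\tag{10}$$

Whenever (10) holds, even non-strictly, we have $V\le-1+2\sigma$ on $\{d_R\le-K_0\}$. Indeed, increase $a$ until $d_R=-K_0$, and use monotonicity and the smallness of $\mu$.

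If (10) failed for some $R\ge R_0$, then at the largest such $R$ it would hold non-strictly, with equality somewhere. This contradicts Lemma 3(b). So (10) holds at $R_0$, and any $P$ with $d_{R_0}(P)\le-K_0$ works. ∎

## 5. The auxiliary problem

Call a solution $U$ in $\mathbb R^9$ *admissible* if it is monotone, nondecreasing in $t$, not identically zero, and satisfies $U(y,x,-t)=-U(x,y,t)$.

**Proposition 5.** For each $T\ge0$ there is an admissible solution with $U(P,T)=-1/2$.

*Proof.* For $R>0$ define the obstacles
$$u_R^+=u(\max(a,R-b),\,b),\qquad u_R^-=u(a,\,\max(b,R-a)).$$
They are monotone, satisfy $u_R^-\le u\le u_R^+$, and equal $u$ where $a+b\ge R$. As $R\to\infty$ they converge locally uniformly to $u^\pm_\infty:=\pm1$.

For $R\in(0,\infty]$ and $\varepsilon>0$, consider
$$U=\mathcal G\,\Phi(\cdot,U),\qquad\Phi(X,w)=\operatorname{median}\{F(u_R^-),\ F(w)+\varepsilon t,\ F(u_R^+)\}.\tag{11}$$
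Iteration from $1$ and from $-1$ gives a largest solution $\overline U$ and a smallest solution $\underline U$. Both are monotone and nondecreasing in $t$. If $R=\infty$, both depend on $t$ alone.

*Uniqueness.* We use the sliding method. Let $\mathcal K=\{a+b\le R,\ |\varepsilon t|\le2\}$ and $X^\tau=(x,y,t+\tau)$ with $\tau>0$. If $X$ or $X^\tau$ lies outside $\mathcal K$, then $\Phi(X^\tau,w')\ge\Phi(X,w)$ for all $w,w'\in[-1,1]$.

Suppose that $\underline U(X^\tau)\ge\overline U(X)$ whenever both points lie in $\mathcal K$. Then $\Phi(X^\tau,\underline U(X^\tau))\ge\Phi(X,\overline U(X))$ everywhere. This inequality is strict at a point of the $t$-axis where $F(\overline U)+\varepsilon t=0$. Hence $\underline U(X^\tau)>\overline U(X)$ everywhere.

The set of such $\tau$ contains all large $\tau$ and is closed in $(0,\infty)$. It is open by compactness of $\mathcal K$, or of its $t$-range when $R=\infty$. Letting $\tau\to0$ gives $\underline U=\overline U=:U_{R,\varepsilon}$.

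Uniqueness gives $U_{R,\varepsilon}(y,x,-t)=-U_{R,\varepsilon}(x,y,t)$. Together with compactness, it shows that $U_{R,\varepsilon}$ is continuous in $\varepsilon$ and tends to $U_{\infty,\varepsilon}$ as $R\to\infty$, locally uniformly.

*Two limits.* The function $U_{\infty,\varepsilon}$ is an odd nondecreasing function of $t$. So for fixed $\varepsilon$ and large $R$ we have $U_{R,\varepsilon}(P,T)>-1/2$.

Now fix $R<\infty$. Let $U_0$ be any limit of $U_{R,\varepsilon}$ as $\varepsilon\to0$, and put $V=\lim_{t\to\infty}U_0$. Then $V$ solves (11) in $\mathbb R^8$ with $\varepsilon=0$, so it is $C^{2s+\alpha}$. On $\{V>u\}$ we have $\Phi\le F(V)$, that is, $LV\le f(V)$. Since $\Phi-F(u)$ has compact support, $V-u=O(r^{-8-2s})$. Lemma 4 gives $U_0(P,T)\le V(P)<-1/2$.

By the intermediate value theorem there are $R_j\to\infty$ and $\varepsilon_j\to0$ with $U_{R_j,\varepsilon_j}(P,T)=-1/2$. A subsequence converges locally uniformly to the required solution. ∎

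## 6. The limits as $t\to\pm\infty$

Throughout this section, $U$ is admissible and $V=\lim_{t\to\infty}U$. We assume that $V\not\equiv1$, and show that $V$ then satisfies the hypotheses of Lemma 4.

**Lemma 6.** $V\ge u$.

*Proof.* Put $V^*(a,b)=-V(b,a)=\lim_{t\to-\infty}U$. Then $V^*\le V$, and $V\ge U(\cdot,0)\ge0$ on $\{z>0\}$.

Let $w_0$ be the odd function equal to $V$ on $\{z>0\}$, and put $w_{k+1}=\mathcal GF(w_k)$. Then $V^*\le w_k\le V$ for all $k$. By (A), the $w_k$ are nonnegative and decreasing in $k$ on $\{z>0\}$. By (B), their limit is $u$ or $0$.

If the limit is $0$, then $V\ge0$. Since $U\not\equiv0$, it follows that $V>0$. As $f'(0)>0$, a small multiple of the first Dirichlet eigenfunction of a large ball is a strict subsolution. Sliding it under $V$ gives $\inf V>0$. Then $\inf V\ge F(\inf V)$ forces $V\equiv1$, a contradiction. ∎

**Lemma 7.** For every $\gamma\in(0,\gamma_1)$ and every $K$, we have $V-u=O(\rho^{-\gamma})$ on $\{|z|\le K\}$. Consequently, $V-g(z)\to0$ at infinity.

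*Proof.* The last assertion follows from the first by monotonicity. We may assume $V\not\equiv u$, so that $V>u$. Let $D(\rho)$ be the value of $V-u$ at the point $(\rho,0)$ of the cone. By Harnack's inequality, $V-u\asymp D(\rho)$ within any fixed distance of that point.

*Sweeping.* Take a continuous family of $t$-independent graph barriers $v_\tau$, with weights $\mu_\tau$ and with $\ell>\ell_0$ everywhere. Let $\Sigma=\{|z|\le K\}$ contain all the sets $\{|d|\le K_0\}$. Let $G$ be a compact set of radii on which (6−) holds for every $\tau$.

Suppose $V>v_\tau-\delta\mu_\tau$ holds on $\Sigma$ for the initial $\tau$, and on $\Sigma\cap\{\rho\notin G\}$ for all $\tau$. Then it holds on $\Sigma$ for all $\tau$. Indeed, the lower version of Lemma 3 applies because $V\ge u$, and it excludes a first contact.

We use the following consequence.

**(S)** There is $c_*>0$ with the following property. Let $h(\rho)$ be a compactly supported graph function, with $\sup m$ small and $\inf\ell$ large. Let $I$ be an interval. Suppose $h\le c_*D$ on $I$, and $Jh\le-c\,m\ell^{-\kappa}$ on the closure $G$ of $\{h>0\}\setminus I$. Then $D\ge c_*h-o(m)$, where $o(m)/m\to0$ as $\ell\to\infty$.

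To prove (S), sweep with $\tau h$ and amplitude $\tau m$ on $\Sigma=\{|z|\le K_0+2\}$, starting from small $\tau>0$. Condition (6−) follows from (5). By (4), the required inequality holds where $h\le0$ and where $\rho\in I$, because $Cm^2\ell^{-2}<\delta\mu$ for small $m$. Finally, evaluate at $\tau=1$ and $z=0$. The constant $c_*$ depends only on Harnack's inequality and on the second relation in (4), with $|h|\le1$.

*Step 1. For each $\alpha\in(0,1)$ there are $c,\theta>0$ such that, for large $R$,*
$$D\ge cR^{-\alpha}D(R)\quad\text{on }[(1-\theta)R,(1+\theta)R].\tag{12}$$

Let $J_0=(-d^2/d\xi^2)^{\kappa/2}$ and $\beta=\alpha/2$. For $\xi\ne0$,
$$J_0|\xi|^{-\beta}=2^\kappa\frac{\Gamma(\frac{\beta+\kappa}2)\,\Gamma(\frac{1-\beta}2)}{\Gamma(\frac\beta2)\,\Gamma(\frac{1-\beta-\kappa}2)}\,|\xi|^{-\beta-\kappa}<0.$$
Smooth $|\xi|^{-\beta}$ in a small neighborhood of $0$, keeping it at least $1$ there and keeping this sign on $|\xi|\ge1$. Subtract $(2N)^{-\beta}$ and cut off far away, where the function is negative. We obtain $\psi\in C_c^\infty(\mathbb R)$ such that:

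- $\psi\le C$, and $\psi\ge cN^{-\beta}$ on $[-N,N]$, with $c,C$ independent of $N$;
- $\psi\le0$ for $|\xi|\ge2N$;
- $J_0\psi<0$ for $1\le|\xi|\le2N$.

Put $h=m\psi((\rho-R)/\ell)$, with (G2) weights. As $\ell/R\to0$, the function $\ell^\kappa Jh/m$ converges to a positive multiple of $J_0\psi$.

By (S), if $M$ is small, $\ell_1\le\ell\le\theta R$, and $D\ge M$ on $[R-\ell,R+\ell]$, then $D\ge c'N^{-\beta}M$ on $[R-N\ell,R+N\ell]$. Here $\ell_1$, $\theta$ and the smallness of $M$ depend on $N$, but $c'$ does not. Fix $N$ with $c'N^{-\beta}\ge N^{-\alpha}$. Start at $\ell=\ell_1$ using Harnack's inequality, and iterate. This gives (12).

*Step 2. If the lemma fails, then $\liminf_{\rho\to\infty}D>0$.*

In that case $D(R_j)\ge R_j^{-\gamma}$ for some $\gamma<\gamma_1$ and some $R_j\to\infty$. Choose $\alpha$ and $\gamma'$ with $\gamma+\alpha<\gamma'<\gamma_1$.

Let $\psi$ be $\rho^{-\gamma'}-\rho^{-\gamma_0}$, cut off in $\{\rho<1/2\}$ so that it vanishes near $0$. The cutoff only raises the function. So (1) gives $J\psi\le-c\rho^{-\gamma'-\kappa}$ for $\rho\ge1$.

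Let $\chi$ be a cutoff with $\chi=1$ on $[0,1]$ and $\chi=0$ beyond $1+\theta$. Let $\phi\ge0$ be a nonzero bump in $(1-\theta,1+\theta)$. For $1\ll R\ll R_j$ put
$$h=m_1\big[\psi(\rho/R)\chi(\rho/R_j)+B(R/R_j)^{\gamma'}\phi(\rho/R_j)\big].$$
Use the (G1) weights $\ell=\sqrt{R^2+r^2}$ and $m=m_1(R/\ell)^{\gamma'}$.

On $[R,(1-\theta)R_j]$, the factor $\chi$ and the bump affect $Jh$ only when $s<1/2$. In that case $\chi$ raises $Jh$ by at most $Cm_1(R/R_j)^{\gamma'}R_j^{-\kappa}$, while the bump lowers it by at least $cB$ times as much. For a fixed large $B$ we therefore have $Jh\le-c\,m\ell^{-\kappa}$ on this interval.

Fix $m_1$ small, and let $I=[(1-\theta)R_j,(1+\theta)R_j]$. By (12), $h\le c_*D$ on $I$ for fixed $R$ and large $j$. So (S) gives $D(2R)\ge cm_1$ for every large $R$.

*Step 3. It is impossible that $\liminf D>0$.*

Put
$$u^\tau=u(a+\sqrt2\tau,\,b)=\max_{|e|\le\sqrt2\tau}u(x+e,y).$$
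Since $V\not\equiv1$, there is a largest $\tau_*\ge0$ with $V\ge u^{\tau_*}$. Let $\Sigma=\{|z|\le K_0+\tau_*+3\}$. We claim that $V-u^{\tau_*}$ has a positive lower limit at infinity in $\Sigma$. If $\tau_*=0$, this is our assumption.

Suppose $\tau_*>0$. Since $\Lambda(0)<0$, there is $\psi\in C_c^\infty(0,\infty)$ with $0\le\psi\le1$, and with $\psi=1$ and $J\psi<0$ on $[1/2,2]$. Take a bump $0\le\phi\le1$ in $(1/2,2)$ with $\phi(1)=1$. For a small fixed $\eta>0$, put
$$h_\tau=\big((\tau_*-\eta)\psi+\tau\phi\big)(\rho/R),\qquad0\le\tau\le2\eta.$$
With $m=1$ and $\ell=R$ large, these graphs satisfy (6−) on $G=[R/2,2R]$.

On the part of $\Sigma$ where $v_\tau\ne u$, we have $v_\tau=g(z+h_\tau)+o(1)$ and $V\ge g(z+\tau_*)-o(1)$ as $R\to\infty$. So sweeping applies. It gives $V\ge g(z+\tau_*+\eta)-o(1)$ on $\Sigma\cap\{\rho=R\}$, which proves the claim.

By the claim and the strong maximum principle, $V-u^{\tau_*}\ge c>0$ on $\Sigma$. Hence $V\ge u(x+e,y)$ on $\Sigma$ for all $|e|\le\sqrt2\tau$, with some $\tau\in(\tau_*,\tau_*+1)$. Wherever $u(x+e,y)>V$ outside $\Sigma$, we have $f'\le-c_0$ between these two values. The maximum principle then gives $V\ge u^\tau$ everywhere, contradicting the choice of $\tau_*$. ∎

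We now use the symmetry of $U$ to improve the decay beyond the exponent $\gamma_1$.

**Lemma 8.** $V\le u+C(1+r)^{-\gamma_2}$.

*Proof. A supersolution on the half-cylinder.* Let $S=\sqrt{\rho^2+t^2}$. There is a smooth positive function $\Theta$ on $[-1,1]$ such that
$$J\big(\rho^{-\gamma_1}\Theta(t/S)\big)>0\quad\text{for }t\ge0.$$
If $s<1/2$, take $\Theta=1$ on $[0,1]$ and $\Theta<1$ on $[-1,0)$, and use $\Lambda(\gamma_1)=0$. If $s\ge1/2$, take $\Theta(\xi)=5+3\xi-\xi^2$. The left side is then $\rho^{-2}S^{-2}(2+9\xi-8\xi^2)$ with $\xi=t/S$.

Put
$$p=S^\eta\big(B_0\,\rho^{-\gamma_1}\Theta(t/S)+\rho^{-\gamma_2}S^{\gamma_2-\gamma_1}\big).$$
The quotient $\rho^\kappa Jp/p$ depends only on $t/\rho$. By dominated convergence it tends to $\Lambda(\gamma_2)>0$ as $t/\rho\to\infty$, uniformly in $\eta\in[0,1]$.

For $\eta=0$, the second summand thus has positive image under $J$ when $t/\rho$ is large. A large $B_0$ makes the quotient positive for all $t\ge0$. By continuity we can then fix a small $\eta>0$ such that
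$$Jp\ge c\,p\,\rho^{-\kappa}\quad\text{for }t\ge0.$$
Note that $p\asymp\rho^{-\gamma_2}S^{\gamma_2-\gamma_1+\eta}\ge\rho^{\eta-\gamma_1}$ everywhere.

*The barriers.* Let $\Psi\le1$ be smooth, concave and nondecreasing, with $\Psi(w)=w$ for $w\le1/2$ and $\Psi$ constant for $w\ge1$. Let $\chi$ be a cutoff with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Fix a large $R$ and let $\ell=\sqrt{R^2+r^2}$. Put
$$k=\epsilon p+B\rho^{-\gamma_2},\qquad h=\chi(\rho/R)\Psi(k),\qquad m=\Psi(k(\ell,t))+B\ell^{-5}.$$
Here $k(\ell,t)$ means $k$ with $\rho$ replaced by $\ell$. These data satisfy (G1), with constants independent of $\epsilon$ and $B$. Let $\Sigma=\{|z|\le K_0+2\}$.

At points where $\ell$ is large and $k<1/2$, we have $h=k\asymp m$. Since $h\le k$ everywhere, at such points with $t\ge0$ we get $Jh\ge Jk\ge c\,m\ell^{-\kappa}$. By (5), condition (6+) holds there, with $c_1$ independent of $\epsilon$ and $B$. This fixes $\delta$ in Lemma 3.

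Choose $\ell_0$ large. By (4) and Lemma 7, we can arrange that on $\{\ell\ge\ell_0\}$:

- $v-u\ge ch$ on $\Sigma$;
- $U\le V<v$ on $\Sigma\cap\{k\ge1/2\}$;
- $U\le-1+2\sigma$ on $\{d<0\}\setminus\Sigma$.

Then fix $B$ so large that $\delta\mu>2$ on $\{\ell\le\ell_0\}$.

*Sliding in $\epsilon$.* We claim that for every $\epsilon>0$,
$$U<v+\delta\mu\quad\text{on }\Sigma.\tag{13}$$
Fix $\epsilon_0>0$. Lemma 7, with $\gamma=\gamma_1-\eta/2$, gives $\rho_1$ such that (13) holds on $\{\rho\ge\rho_1\}$ for all $\epsilon\ge\epsilon_0$. So (13) can fail only in $\{\rho<\rho_1,\ \ell>\ell_0,\ k<1/2\}$. This set is bounded uniformly in $\epsilon\ge\epsilon_0$, and it is empty for large $\epsilon$.

Suppose (13) fails for some $\epsilon\ge\epsilon_0$. At the largest such $\epsilon$ it holds non-strictly, with equality at a point $X$ of this set. Lemma 3(b) excludes $t(X)\ge0$.

Suppose $t(X)<0$. By Lemma 3(a), $w=v+C\mu-U\ge0$ everywhere. We have $w(X)\le C\mu(X)$, and $|Lw|\le C(w+\mu)$ by Lemma 2(a). Let $X'$ be the point of $\mathcal C$ nearest to $X$. Harnack's inequality gives $w(X')\le C\mu(X)$.

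On the other hand, $U$ vanishes on $\mathcal C\cap\{t=0\}$ and is nondecreasing in $t$, so $U(X')\le0$. Hence $w(X')\ge v(X')\ge c\,m(X)$. These constants do not depend on $B$, $\epsilon$ or $\ell_0$. Since $\mu/m\to0$ as $\ell\to\infty$, this is a contradiction when $\ell_0$ is large. This proves (13).

By Lemma 3(a), $U\le v+C\mu\le u+Cm$ everywhere. Let $\epsilon\to0$, and then $t\to\infty$. ∎

## 7. Proofs of the theorems

**Proof of Theorem 1.** Fix $T\ge0$, and let $U^T$ be the solution from Proposition 5. Its limit $V$ as $t\to\infty$ satisfies $V(P)\ge-1/2$. If $V\not\equiv1$, Lemmas 8 and 4 give $V(P)<-1/2$. Hence $V\equiv1$. By symmetry, the limit as $t\to-\infty$ is $-1$.

The function $\partial_tU^T$ is nonnegative and not identically zero. It equals $\mathcal G(F'(U^T)\partial_tU^T)$, so it is positive.

A one-dimensional function that is invariant under $O(4)\times O(4)$ depends on $t$ alone. But $U^T(P,T)=-1/2<0\le U^T(0,T)$. So $U^T$ is not one-dimensional. ∎

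**Proof of Theorem 2.** For a solution $U$ and $\phi\in C_c^\infty$ with $|U+\phi|\le1$, the energy difference between $U+\phi$ and $U$ is
$$\mathcal E_U(\phi)=\frac12\int\phi\,L\phi-\int\!\!\int_0^{\phi(X)}\big(f(U+\xi)-f(U)\big)\,d\xi\,dX.$$
Global minimality means $\mathcal E_U\ge0$. This property passes to locally uniform limits with values in $(-1,1)$.

By Theorem 1 and (C), each $U^T$ is a global minimizer. Let $U^\infty$ be a subsequential limit as $T\to\infty$. Then $U^\infty(P,t)\le-1/2$ for all $t$, so $U^\infty$ is admissible and $V=\lim_{t\to\infty}U^\infty$ is not identically $1$. By Lemma 7, $V-g(z)\to0$ at infinity. In particular $V$ is nonconstant, and $|V|<1$. As a limit of translates of $U^\infty$, it is a global minimizer in $\mathbb R^9$.

It remains to pass to $\mathbb R^8$. Let $\phi\in C_c^\infty(\mathbb R^8)$ with $|V+\phi|\le1$. Let $\chi_N(t)$ be a cutoff equal to $1$ on $[-N,N]$, with transitions of unit length. By interpolation, $\int\chi_NL\chi_N=O(N^{1-s})$. The inequality $(|\xi|^2+\tau^2)^s\le|\xi|^{2s}+|\tau|^{2s}$ in Fourier variables gives
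$$0\le\mathcal E_V^{\mathbb R^9}(\phi\chi_N)\le2N\,\mathcal E_V^{\mathbb R^8}(\phi)+O(N^{1-s}).$$
Letting $N\to\infty$ shows that $V$ is a global minimizer in $\mathbb R^8$. ∎

## References

[BDG] E. Bombieri, E. De Giorgi, E. Giusti, *Minimal cones and the Bernstein problem*, Invent. Math. 7 (1969).

[CEF] X. Cabré, I. U. Erneta, J.-C. Felipe-Navarro, *A Weierstrass extremal field theory for the fractional Laplacian*, Adv. Calc. Var. 17 (2024).

[Ci] E. Cinti, *Saddle-shaped solutions for the fractional Allen–Cahn equation*, Discrete Contin. Dyn. Syst. Ser. S 11 (2018).

[CLW] H. Chan, Y. Liu, J. Wei, *A gluing construction for fractional elliptic equations. Part I: a model problem on the catenoid*, preprint (2017).

[CS] L. Caffarelli, L. Silvestre, *An extension problem related to the fractional Laplacian*, Comm. Partial Differential Equations 32 (2007).

[CT] A. Chambolle, G. Thouroude, *Homogenization of interfacial energies and construction of plane-like minimizers in periodic media through a cell problem*, Netw. Heterog. Media 4 (2009).

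[DdPW] J. Dávila, M. del Pino, J. Wei, *Nonlocal s-minimal surfaces and Lawson cones*, J. Differential Geom. 109 (2018).

[DNVV] S. Dipierro, M. Novaga, E. Valdinoci, R. Villa, *Non-local planelike minimizers and Γ-convergence of periodic energies to a local anisotropic perimeter*, arXiv:2601.08677.

[dPKW] M. del Pino, M. Kowalczyk, J. Wei, *On De Giorgi's conjecture in dimension N ≥ 9*, Ann. of Math. 174 (2011).

[dPW] M. del Pino, J. Wei, *Minimality of the Simons cone and entire minimal graphs for the fractional perimeter*, arXiv:2612.00928.

[DSV] S. Dipierro, J. Serra, E. Valdinoci, *Improvement of flatness for nonlocal phase transitions*, arXiv:1611.10105.

[FS] J.-C. Felipe-Navarro, T. Sanz-Perela, *Uniqueness and stability of the saddle-shaped solution to the fractional Allen–Cahn equation*, arXiv:1810.08483.

[JM] D. Jerison, R. Monneau, *Towards a counter-example to a conjecture of De Giorgi in high dimensions*, Ann. Mat. Pura Appl. 183 (2004).

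[LS] S. Lee, L. Sarnataro, *A uniqueness theorem for Allen–Cahn global minimizers asymptotic to the Simons cone*, arXiv:2611.13435.

[LWW] Y. Liu, K. Wang, J. Wei, *Global minimizers of the Allen–Cahn equation in dimension n ≥ 8*, J. Math. Pures Appl. 108 (2017).

[NP] M. Novaga, E. Paolini, *Fractional minimality of the Simons cone for s close to 1*, arXiv:2611.32338.

[P] G. Palatucci, *A singular Lawson cone minimizing the fractional perimeter in dimension seven*, arXiv:2611.33496.

[S] O. Savin, *Rigidity of minimizers in nonlocal phase transitions*, I and II, arXiv:1610.09295 and arXiv:1802.01710.
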